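\documentclass[a4paper,10pt]{scrartcl}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,amsthm,hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ua}{\underline{a}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{The critical dimension for random walk among moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a simple random walk on $\bZ^d$ which is killed at a finite rate by a Poisson system of independently moving traps, and which is conditioned to survive up to time $t$ under the annealed law. This walk was known to be subdiffusive for $d=1$ and to obey an invariance principle for $d\geq6$. We treat the remaining dimensions and show that, for all values of the parameters, it rescales to a non-degenerate Brownian motion if and only if $d\geq5$. For $d=3,4$ the whole path stays within distance $o(\sqrt t)$ of the origin, although the traps are transient. The proofs start from an expansion of the environment seen from the walker over the possible pasts of the walk.
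\end{abstract}

\section{Introduction and main results}

\subsection{Background and motivation}

We study a random walk $(X_s)$ on $\bZ^d$ which may be killed whenever it meets a trap. The basic questions about such models are how likely the walk is to survive for a long time, and what its path looks like if it does.

The traps may be immobile or mobile. For immobile Poissonian traps both questions are well understood, see Sznitman \cite{Szn}: the walk survives by staying in a large region without traps. Much less is known when the traps perform independent random walks. The walk then clears a region around itself, and this region refills only diffusively. As a result, distant parts of the path attract each other with a strength which decays polynomially in the time between them.

The leading order of the survival probability among mobile traps was found by Drewitz, G\"artner, Ram\'irez and Sun \cite{DGRS}. Under the annealed law it decays subexponentially for $d\leq2$ and exponentially for $d\geq3$. Concerning the path, Athreya, Drewitz and Sun \cite{ADS17} proved that for $d=1$ the conditioned walk stays within distance $t^{11/24+\epsilon}$ of the origin, with probability tending to one; see also the survey \cite{ADS19}. The same authors later obtained an invariance principle for $d\geq6$ in \cite{ADS}, using the thermodynamic formalism for potentials of summable variation. To our knowledge the dimensions $2\leq d\leq5$ have remained open.

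In this article we decide whether the conditioned walk is diffusive in each of these dimensions. The survival probability suggests a change of behaviour between $d=2$ and $d=3$. For the path, the change occurs between $d=4$ and $d=5$.

Our starting point is an idea of Bethuelsen and V\"ollering \cite{BV}, developed for random walks whose jump probabilities are read from a dynamic environment. They expand the law of the environment seen from the walker as a mixture, over backward trajectories, of the environment conditioned on what was observed along one trajectory. If these conditional laws forget the observation, limit theorems follow. Here the observation is that the walker has not been killed, and the conditional laws are explicit Poisson fields (Theorem \ref{thm expansion}). For $d\geq5$ they forget the trajectory. For $d=3,4$ we use the expansion in the opposite direction: the environment remembers the trajectory, and we show that this memory holds the walker in place.

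Several other tools are borrowed. The regeneration structure for $d\geq5$ follows the treatment of the polaron by Mukherjee and Varadhan \cite{MV} and by Betz and Polzer \cite{BP}. Gaussian domination and repeated reflection come from \cite{FSS,FILS}, and exponential weights from Davies \cite{Dav}. One of our test fields imitates the dressing transformation of \cite{Nel}. For $d=2$ we use a quantitative form of the two-point rearrangement of \cite{BS,PS}.

\subsubsection*{Outline}
The model and the main results follow in the next two subsections. Section \ref{sec applications} contains three applications. Section \ref{sec tools} presents the expansion and the estimates built on it. The remaining proofs are collected in Section \ref{sec proofs}.

\subsection{The model}

Fix $\kappa,\nu,\gamma\in(0,\infty)$. Constants $c,C\in(0,\infty)$ may depend on these parameters and on $d$.

\subsubsection*{The environment}
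Let $\pi$ be the product of Poisson$(\nu)$ laws on $\bZ^d$. Traps are placed according to $\pi$ and move as independent simple random walks with jump rate $1$. Other rates reduce to this one by a time change. We write $\eta_s(x)$ for the number of traps at $x$ at time $s$, $\bP$ for the law of $(\eta_s)$, and $\bP_\eta$ for the law started from $\eta$. The measure $\pi$ is reversible.

Denote by $\Delta$ the generator of one trap, by $p_s(x)$ its heat kernel and by $o$ the origin. We use the local central limit theorem and the usual bounds on differences of $p_s$ without comment. In particular $p_s(x)\leq p_s(o)\sim(d/2\pi s)^{d/2}$, and $p_s(o)$ is decreasing.

\subsubsection*{The random walk}
Under $P$, let $X=(X_s)$ be a simple random walk with jump rate $\kappa$ and $X_0=o$, independent of the traps. It is killed at rate $\gamma\eta_s(X_s)$. The annealed survival probability and the conditioned law are
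\[
Z_t:=E\,\bE\big[e^{-\gamma\int_0^t\eta_s(X_s)ds}\big],\qquad
\PP_t(dX):=Z_t^{-1}\,\bE\big[e^{-\gamma\int_0^t\eta_s(X_s)ds}\big]P(dX).
\]
An event holds \emph{with high probability} if its $\PP_t$-probability tends to $1$ as $t\to\infty$. We write $X^1$ for the first coordinate of $X$, $D(I)$ for the diameter of $\{X_s\colon s\in I\}$, and $D_t:=D([0,t])$.

\subsection{Main results}

\begin{thm}[Invariance principle]\label{thm high}
Let $d\geq5$. There is $\sigma\in(0,\infty)$ such that, under $\PP_t$, the process $(X_{st}/\sqrt t)_{s\in[0,1]}$ converges weakly in the Skorokhod topology to a Brownian motion with covariance $\sigma^2\,\mathrm{Id}$.
\end{thm}

Theorem \ref{thm high} extends the result of \cite{ADS} to $d=5$, and gives $\sigma>0$ without any restriction on the parameters. Our principal result is that it cannot be extended further.

\begin{thm}[Subdiffusivity in dimensions three and four]\label{thm sub}
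Let $d\in\{3,4\}$. For every $\epsilon>0$,
\[
\lim_{t\to\infty}\PP_t\Big(\sup_{s\leq t}|X_s|>\epsilon\sqrt t\Big)=0 .
\]
\end{thm}

In the plane we prove a weaker form of subdiffusivity, which does not rule out excursions of total duration $o(t)$.

\begin{thm}[Subdiffusivity in dimension two]\label{thm two}
Let $d=2$. For every $\epsilon>0$, with high probability, the set of $(r,s)\in[0,t]^2$ with $|X_s-X_r|>\epsilon\sqrt t$ has Lebesgue measure at most $\epsilon t^2$.
\end{thm}

Together with the bound of \cite{ADS17} for $d=1$, these theorems give the following.

\begin{cor}[Critical dimension]
Under $\PP_t$, the diffusively rescaled walk converges to a non-degenerate Brownian motion if and only if $d\geq5$.
\end{cor}

\begin{rem}
A formal second order calculation suggests displacements of order $t^{1/4}$ for $d=3$ and $(t/\log t)^{1/2}$ for $d=4$. We do not prove these orders. Nor do we treat hard traps, $\gamma=\infty$.
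\end{rem}

\section{Applications}\label{sec applications}

\subsection{The survival probability}
The function $-\log Z_t$ is subadditive (see Subsection \ref{sec expansion}). Hence there is $\lambda=\lambda(\nu)\geq0$ with
\[
Z_t=e^{-\lambda t-g(t)},\qquad 0\leq g(t)=o(t).
\]
By \eqref{eq Gibbs} below, $\lambda$ is concave in $\nu$. Let $\alpha$ be its right derivative, which is positive for $d\geq3$ by \eqref{eq a bounds}. For $d\geq3$ put
\[
N(t):=\int_0^\infty\min(s,t)\,p_s(o)\,ds=\int_0^t\int_r^\infty p_s(o)\,ds\,dr .
\]
Then $N(t)\sim4(3/2\pi)^{3/2}\sqrt t$ for $d=3$, $N(t)\sim4\pi^{-2}\log t$ for $d=4$, and $N$ is bounded for $d\geq5$. The next result adds a second term to the asymptotics of \cite{DGRS}.

\begin{thm}\label{thm survival}
For $d\in\{3,4\}$ we have $g(t)\sim\nu\alpha^2N(t)$ as $t\to\infty$. For $d\geq5$ the function $g$ is bounded.
\end{thm}

\subsection{The environment seen from the walker}

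\begin{cor}\label{cor density}
Let $\psi_t$ be the density with respect to $\pi$ of the law of $\eta_t(X_t+\cdot)$, given survival up to time $t$. For $d\geq5$, $\psi_t$ converges in $L^2(\pi)$. For $d\in\{3,4\}$, $\norm{\psi_t}_{L^2(\pi)}\to\infty$.
\end{cor}

\subsection{Walks with a drift}
For $b\in\mathbb R^d$, let $\PP_t^b$ be the conditioned law of the walk which jumps by the unit vector $e$ at rate $\kappa e^{b\cdot e}/2d$. In three dimensions the conditioning cancels a small drift completely.

\begin{cor}\label{cor drift}
Let $d=3$. If $|b|$ is small enough, then $\PP^b_t(D_t\leq C\sqrt t)\to1$.
\end{cor}

\section{Understanding the conditioned environment}\label{sec tools}

\subsection{Expansion over the past of the walker}\label{sec expansion}

Fix a path $X$. Let each trap \emph{fire} at rate $\gamma$ while it is at the site of the walker, so that survival means that no trap fires. Let $\fm$ be the law of one trap and its firing times, summed over all starting sites. For a time interval $I$ define
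\[
W(I):=\fm(\text{the trap fires during }I),
\]
which is subadditive in $I$ and invariant under time reversal of the path. For $s\in I$, consider a trap which is at $X_s$ at time $s$. Let $a^-_I(s)$, respectively $a^+_I(s)$, be $\gamma$ times the probability that it does not fire in $I$ before, respectively after, time $s$. We omit the index when $I$ is the whole time interval. Decomposing at the first and last firing gives, for $I$ to the left of $J$,
\begin{equation}\label{eq two firings}
W(I)=\int_Ia^\pm_I,\qquad
\fm(\text{fires in $I$ and in $J$})=\int_I\int_Ja^-_I(r)a^+_J(s)\,p_{s-r}(X_s-X_r)\,ds\,dr .
\end{equation}
Let $d\geq3$ and $\ua:=\gamma\exp(-\gamma\int_0^\infty p_s(o)ds)$. Jensen's inequality and a first moment bound on the firings outside $I$ give
\begin{equation}\label{eq a bounds}
\ua\leq a^\pm_I\leq\gamma,\qquad 0\leq W(I)-\int_Ia^\pm_J\leq\gamma^2N(|I|)\quad\text{for }I\subset J.
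\end{equation}

For real $f\in\ell^1(\bZ^d)$ let $e(f)(\eta):=\prod_y(1+f(y))^{\eta(y)}e^{-\nu f(y)}$. If $f\geq-1$, this is the density of the Poisson field with intensity $\nu(1+f)$. These functions span a dense subspace of $L^2(\pi)$, and $\langle e(f),e(f')\rangle=e^{\nu\langle f,f'\rangle}$.

\begin{thm}[Expansion]\label{thm expansion}
Fix $X$, let $f_0\in\ell^1$, and let $\partial_sf_s=\Delta f_s-\gamma\ind_{\{X_s\}}(1+f_s)$. For bounded $F$,
\begin{equation}\label{eq evolution}
\bE\big[e(f_0)(\eta_0)\,e^{-\gamma\int_0^t\eta_s(X_s)ds}F(\eta_t)\big]
=e^{-\nu\gamma\int_0^t(1+f_s(X_s))ds}\,\langle e(f_t),F\rangle .
\end{equation}
In particular, with $h_s:=\int_0^sa^-(r)\,p_{s-r}(\cdot-X_r)\,dr$,
\begin{equation}\label{eq Gibbs}
\PP_t(dX)=Z_t^{-1}e^{-\nu W([0,t])}P(dX),\qquad \psi_t=\EE_t\big[e(-h_t(X_t+\cdot))\big].
\end{equation}
\end{thm}

\begin{proof}
Given $\eta_t$, the traps run backwards in time independently. By the Feynman--Kac formula the left side of \eqref{eq evolution} equals
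\[
e^{-\nu\sum_yf_0(y)}\int F(\eta)\prod_y(1+f_t(y))^{\eta(y)}\,\pi(d\eta).
\]
Since $\partial_s\sum_yf_s(y)=-\gamma(1+f_s(X_s))$, this is \eqref{eq evolution}. If $f_0=0$, then $f_s=-h_s$ and $\gamma(1+f_s(X_s))=a^-(s)$. Averaging over $X$ gives \eqref{eq Gibbs}.
\end{proof}

The first formula in \eqref{eq Gibbs} is well known \cite{DGRS}. The second is the analogue of \cite[Theorem 3.1]{BV}. The first formula and the subadditivity of $W$ give $Z_{s+t}\geq Z_sZ_t$. For $d\geq3$, \eqref{eq a bounds} gives $Z_{nt}\leq Z_t^ne^{n\nu\gamma^2N(t)}$, so that
\begin{equation}\label{eq g crude}
g(t)\leq\nu\gamma^2N(t).
\end{equation}

\subsection{A norm on path functionals}

A \emph{weight of length $\ell$} is a $P$-integrable function $\Phi\geq0$ of $(X_s)_{s\leq\ell}$. It can be evaluated on the increments in any interval of length $\ell$. We write $\Phi^*$ for $\Phi$ evaluated at the reversed path $(X_{\ell-s}-X_\ell)_{s\leq\ell}$, and $\Phi_1\otimes\Phi_2$ for the product of two weights evaluated on consecutive intervals. Define an operator on $L^2(\pi)$ by
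\[
\cT[\Phi]F(\eta):=e^{\lambda\ell}\,E\,\bE_\eta\big[\Phi(X)\,e^{-\gamma\int_0^\ell\eta_s(X_s)ds}\,F(\eta_\ell(X_\ell+\cdot))\big],
\]
and let $\cT_\ell$ be the operator of the constant weight $1$. These operators preserve positivity, and
\[
\cT[\Phi]^*=\cT[\Phi^*],\qquad \cT[\Phi_1]\cT[\Phi_2]=\cT[\Phi_1\otimes\Phi_2],\qquad
\langle1,\cT[\Phi]1\rangle=e^{-g(\ell)}\EE_\ell[\Phi].
\]
Let $\norm\Phi$ be the operator norm of $\cT[\Phi]$ and $w(\Phi):=\sup_{\norm F_2=1}|\langle F,\cT[\Phi]F\rangle|$ its numerical radius. Then $\norm{\Phi_1\otimes\Phi_2}\leq\norm{\Phi_1}\norm{\Phi_2}$ and $\norm{\Phi^*}=\norm\Phi$. Since $\pi$ is stationary and translation invariant, $\norm\Phi\leq e^{\lambda\ell}E[\Phi]$.

\begin{lem}\label{lem norm}
The following holds in every dimension.
\begin{description}
\item[a)] $\norm\Phi=\lim_{m\to\infty}\EE_{2m\ell}[(\Phi\otimes\Phi^*)^{\otimes m}]^{1/2m}$. In particular $\norm1=1$ and $g$ is non-decreasing.
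\item[b)] Both $\norm\Phi$ and $w(\Phi)$ are suprema of integrals of $\Phi$ against measures of mass at most $1$. Hence they satisfy the inequalities of Markov, H\"older and Minkowski.
\item[c)] If $\Phi$ is evaluated on $[r,s]\subset[0,t]$, then
$\EE_t[\Phi]\leq e^{g(t)-g(2r)/2-g(2t-2s)/2}\norm\Phi\leq e^{g(t)}\norm\Phi$.
\item[d)] If $Y^*=-Y$, then $w(e^Y)=\norm{\cosh Y}$ and
$\frac12\norm{(e^Y)^{\otimes n}}\leq w((e^Y)^{\otimes n})\leq\norm{\cosh Y}^n$.
\item[e)] $\norm{\cosh\theta X^1_\ell}\leq e^{\kappa\ell(\cosh\theta-1)}$. For $\ell\geq1$ and $x>0$ we have
$\norm{D_\ell^4}\leq C\ell^2$ and $\norm{\ind_{\{D_\ell>x\}}}\leq C\ell\, e^{-c\min(x^2/\ell,\,x)}$.
\end{description}
\end{lem}

The next lemma says that the walker meets new traps at rate at least $\alpha$, and sharpens \eqref{eq g crude}. It does not require $\lambda$ to be differentiable.

\begin{lem}\label{lem alpha}
Let $d\in\{3,4\}$.
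\begin{description}
\item[a)] For $\epsilon>0$ there is $c_\epsilon>0$ with $\norm{\ind_{\{W([0,\ell])\leq(\alpha-\epsilon)\ell\}}}\leq e^{-c_\epsilon\ell}$ for all $\ell>0$.
\item[b)] $\limsup_{t\to\infty}g(t)/N(t)\leq\nu\alpha^2$.
\end{description}
\end{lem}

\subsection{Gaussian domination}

By \eqref{eq Gibbs}, the past of the walker leaves a deficit $h_s$ in the density of traps. By time reversal its future leaves a deficit too. Our main tool says that these two deficits must nearly agree.

Let $0=t_0<\dots<t_n=t$. At time $t_j$ we \emph{insert} the function $\chi_j=\chi_j^\circ(\cdot-X_{t_j})$, where $\chi_j^\circ\in\ell^1(\bZ^d)$ is real and deterministic. Define
\begin{gather*}
k_s:=\sum_{t_j<s}e^{(s-t_j)\Delta}\chi_j,\qquad k^*_s:=\sum_{t_j>s}e^{(t_j-s)\Delta}\chi_j,\\
S:=\int_0^t\big(a^-(s)k^*_s(X_s)-a^+(s)k_s(X_s)\big)ds,\\
Q:=\frac12\sum_{i,j}\langle\chi_i,e^{|t_i-t_j|\Delta}\chi_j\rangle+2\gamma t\norm k_\infty\norm{k^*}_\infty ,
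\end{gather*}
where the suprema are over $[0,t]\times\bZ^d$.

\begin{thm}[Gaussian domination]\label{thm GD}
If $\Phi_j$ is a weight of length $t_j-t_{j-1}$ for $1\leq j\leq n$, then
\[
\EE_t\big[e^{\nu(S-Q)}\,\Phi_1\otimes\dots\otimes\Phi_n\big]\leq e^{g(t)}\prod_{j=1}^n\norm{\Phi_j}.
\]
\end{thm}

\begin{rem}\label{rem GD}
If the weights prescribe the increments $X_{t_j}-X_{t_{j-1}}$, then the $\chi_j$ may be arbitrary deterministic functions. If all $\Phi_j=1$, then by Riemann sums and Fatou's lemma we may also insert $\beta(s)\chi(\cdot-X_s)\,ds$ continuously in time, for a step function $\beta$.
\end{rem}

From Theorem \ref{thm GD} we derive two improvements of the diffusive bound in Lemma \ref{lem norm}e).

\begin{thm}\label{thm three}
Let $d=3$. There is $\theta>0$ such that $\norm{e^{\theta D_\ell}}\leq e^{C\sqrt\ell}$ for all $\ell\geq1$.
\end{thm}

\begin{thm}\label{thm four}
Let $d=4$. Then $\big\Vert e^{\theta X^1_\ell}\big\Vert\leq2\exp(C\theta^2\ell/\log\ell)$ for all $\ell\geq2$ and $|\theta|\leq\ell^{-1/3}$.
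\end{thm}

Combined with the factor $e^{g(t)}$ of Lemma \ref{lem norm}c), both bounds only give $|X_t|=O(\sqrt t)$. The proof of Theorem \ref{thm sub} consists in removing this factor to leading order.

\section{Proofs}\label{sec proofs}

Subsections \ref{sec proofs main} and \ref{sec proofs appl} deduce the main results and the applications from Section \ref{sec tools}. The statements of that section are proved in the remaining subsections.

\subsection{Proof of main results}\label{sec proofs main}

\begin{proof}[Proof of Theorem \ref{thm high}]
A trap which fires $j\geq1$ times has $j-1$ pairs of consecutive firings. Hence
\[
W(I)=\gamma|I|-\iint_{r<s,\ r,s\in I}q(r,s)\,dr\,ds,
\]
where $q(r,s)\geq0$ is the $\fm$-density of consecutive firings at $r$ and $s$. It depends only on the increments in $[r,s]$. Given $X$, sample a Poisson process of arcs $(r,s)$ with intensity $\nu q$. Call an integer $j\in(0,t)$ a \emph{cut} if no arc has $r<j<s$. This has conditional probability $\exp(-\nu[W([0,j])+W([j,t])-W([0,t])])$.

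For an integer $n\geq1$, let $\iota_n(X)$ be the probability that the arcs inside $[0,n]$ leave no cut in $(0,n)$. Put
\[
F_n(dX):=e^{\lambda n-\nu W([0,n])}\iota_n(X)P(dX),\qquad z(t):=e^{-g(t)}.
\]
Under $\PP_t$, the first cuts $0=n_0<n_1<\dots<n_j<t$ and the pieces of the path between them have the joint law
\begin{equation}\label{eq pieces}
\frac{z(t-n_j)}{z(t)}\bigotimes_{i=1}^jF_{n_i-n_{i-1}} .
\end{equation}
In particular $z(n)=\sum_{i=1}^n|F_i|\,z(n-i)$, where $|F_i|$ is the total mass. By \eqref{eq g crude}, $c\leq z\leq1$. Therefore $1-\sum_i|F_i|x^i=(\sum_nz(n)x^n)^{-1}$ is of order $1-x$ as $x\uparrow1$. It follows that $\sum_i|F_i|=1$ and $\sum_ii|F_i|<\infty$.

Let $\PP_\infty$ be the law of the concatenation of independent pieces with law $\sum_iF_i$, and let $T_j$ be its renewal times. The ratio in \eqref{eq pieces} is at least $1$. Thus, for integer $\ell$, the total variation distance of $\PP_t$ and $\PP_\infty$ on $[0,t-\ell]$ is at most
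\[
\PP_\infty(\text{no renewal in }[t-\ell,t))\leq\sum_{n\geq\ell}\PP_\infty(T_1\geq n),
\]
which tends to $0$ as $\ell\to\infty$, uniformly in $t$. By Lemma \ref{lem norm}c),e), $\EE_t[D(I)^4]\leq C|I|^2$ for $|I|\geq1$, and this bound passes to $\PP_\infty$. So it suffices to prove the theorem under $\PP_\infty$, where the rescaled paths are tight with continuous limit points.

Since $T_j/j$ converges to a finite constant, $X_{T_j}/\sqrt j$ is tight. The variable $X_{T_j}$ is a sum of $j$ independent copies of the symmetric variable $X_{T_1}$, so $X_{T_1}$ has finite variance. Its covariance is a multiple of the identity by lattice symmetry, and is non-zero because $\iota_1=1$. Donsker's theorem for $(X_{T_j})$, the law of large numbers for $(T_j)$ and the tightness above conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm sub} and \ref{thm survival} for $d=3$]
Fix a small $\delta>0$. Constants do not depend on $\delta$, and $t$ is large depending on $\delta$. Let $L:=\delta t$, $n:=\lceil\delta^{-4}\rceil$, $\tau:=t/n$ and $I_j:=[(j-1)\tau,j\tau]$. By Theorem \ref{thm three}, Lemma \ref{lem alpha}a), Lemma \ref{lem norm}c) and \eqref{eq g crude}, for large $C_1$ the event
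\[
\mathcal E:=\Big\{\sum_jD(I_j)\leq C_1\sqrt{nt},\quad W(I_j)\geq(\alpha-\delta)\tau\text{ for all }j\Big\}
\]
holds with high probability. On $\mathcal E$ the vector $(X_{j\tau})_{j\leq n}$ takes at most $t^{Cn}$ values. Fix one of them, and let $x_s:=X_{(j-1)\tau}$ for $(j-1)\tau\leq s<j\tau$. With $G_L:=\int_L^\infty p_u\,du$, put
\[
A^+_s:=G_L(o)-\int_s^tp_{L+r-s}(x_s-x_r)dr,\qquad A^-_s:=G_L(o)-\int_0^sp_{L+s-r}(x_s-x_r)dr .
\]
Then $0\leq A^\pm\leq CL^{-1/2}$, and $A^\pm$ varies by at most $C\tau L^{-3/2}$ in the interior of each $I_j$. Both functions have the same integral
\begin{gather*}
\mathcal I=\int_0^tG_{L+s}(o)\,ds+\mathcal J\ \geq\ N(t)-C\sqrt L+\mathcal J,\\
\mathcal J:=\iint_{0<r<s<t}\big(p_{L+s-r}(o)-p_{L+s-r}(x_s-x_r)\big)dr\,ds .
\end{gather*}

Let $\phi_s:=-\alpha(G_L-G_{t^2})(\cdot-x_s)$ for $s\in[0,t)$, and $\phi_s:=0$ otherwise. At each time $j\tau$, $0\leq j\leq n$, insert the jump of $\phi$. Integration by parts gives
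\[
k_s=\phi_s+\int_0^se^{(s-r)\Delta}\Delta\phi_r\,dr,\qquad k^*_s=-\phi_s-\int_s^te^{(r-s)\Delta}\Delta\phi_r\,dr .
\]
Since $\Delta G_L=-p_L$, both fields are bounded by $CL^{-1/2}$. Moreover, inside $I_j$ we have $k_s^*(X_s)=\alpha A^+_s$ and $-k_s(X_s)=\alpha A^-_s$ up to an error $C(D(I_j)/L+1/t)$. On $\mathcal E$, \eqref{eq a bounds} gives $\int_{I_j}a^\pm\geq(\alpha-2\delta)\tau$, and hence
\[
S\geq2\alpha^2\mathcal I-C\big(\tau\sqrt{nt}/L+1+t\tau L^{-3/2}+\delta tL^{-1/2}\big)\geq2\alpha^2\mathcal I-C\sqrt{\delta t}.
\]
Let $\omega(\xi)\geq0$ be the Fourier symbol of $-\Delta$. Integrating by parts in both time variables, the first term of $Q$ equals
\[
\alpha^2\int_{[-\pi,\pi]^3}\big(e^{-L\omega}-e^{-t^2\omega}\big)^2
\Big[\frac t\omega-\iint_{0<r<s<t}e^{-(s-r)\omega}\cos\big(\xi\cdot(x_s-x_r)\big)dr\,ds\Big]\frac{d\xi}{(2\pi)^3}.
\]
The bracket is non-negative and the square is at most $e^{-L\omega}$. Thus $Q\leq\alpha^2\mathcal I+Ct/L$. By Lemma \ref{lem alpha}b) we obtain, on $\mathcal E$,
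\begin{equation}\label{eq sharp}
\nu(S-Q)\geq\nu\alpha^2(N(t)+\mathcal J)-C\sqrt{\delta t}\geq g(t)+\nu\alpha^2\mathcal J-C\sqrt{\delta t}.
\end{equation}
Apply Theorem \ref{thm GD} with weights which prescribe the increments, the $i$-th of them multiplied by $e^{\theta D(I_i)}$, with $\theta$ from Theorem \ref{thm three}. Summing over the increments gives
\[
\EE_t\big[\ind_{\mathcal E}\,e^{\nu\alpha^2\mathcal J+\theta D(I_i)}\big]\leq e^{C\sqrt{\delta t}},\qquad 1\leq i\leq n.
\]
If we use only the first inequality of \eqref{eq sharp}, the same argument gives $g(t)\geq\nu\alpha^2N(t)-C\sqrt{\delta t}$. This proves Theorem \ref{thm survival} for $d=3$.

We have shown that, with high probability, $\mathcal J+\max_iD(I_i)\leq C\sqrt{\delta t}$. As $\delta$ is arbitrary, the rescaled paths are tight with continuous limit points. Restricting the Fourier integral to $|\xi|\leq t^{-1/2}$ shows that $p_u(o)-p_u(x)\geq ct^{-3/2}\min(1,|x|^2/t)$ for $u\leq2t$. Therefore, with high probability,
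\[
t^{-2}\int_0^t\int_0^t\min(1,|X_s-X_r|^2/t)\,dr\,ds\leq C\sqrt\delta .
\]
So every limit point is a constant path, and hence equal to $0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm sub} and \ref{thm survival} for $d=4$]
We first show that the path is subdiffusive on most scales near time $0$. Let $\vartheta_\ell:=(\log(2\ell)/\ell)^{1/2}$. By Theorem \ref{thm four} and H\"older's inequality, $\norm{e^{\vartheta_\ell|X_\ell|}}\leq C$ for $\ell\geq1$. Fix $r_0\in[1,2)$, and let $r_j:=2^jr_0$ for $j\geq0$ and $r_{-1}:=0$. Lemma \ref{lem norm}c), \eqref{eq g crude} and Jensen's inequality give
\[
\sum_{j\geq0\colon r_j\leq t}\vartheta_{r_j-r_{j-1}}\EE_t|X_{r_j}-X_{r_{j-1}}|\leq C\log t.
\]
The coefficients decay geometrically, so also $\sum_{r_j\leq t}\vartheta_{r_j}\EE_t|X_{r_j}|\leq C\log t$. Integrating over $r_0$ yields $\int_1^t\vartheta_r\EE_t|X_r|\,dr/r\leq C\log t$. We use this for $r\geq\log t$ and a trivial bound otherwise, and find
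\begin{equation}\label{eq most scales}
\int_0^t\EE_t\Big[\min\Big(1,\frac{|X_r|}{\sqrt{1+r}}\Big)\Big]\frac{dr}{1+r}=o(\log t).
\end{equation}

Now cut $[0,2t]$ in the middle and reverse the first half. Let $X,\tilde X$ be independent with law $\PP_t$. By the monotonicity of $g$, \eqref{eq two firings} and Jensen's inequality,
\[
g(t)\geq\log\frac{Z_{2t}}{Z_t^2}\geq\nu\int_0^t\int_0^t\EE_t\otimes\EE_t\big[a^+(r)\tilde a^+(s)\,p_{r+s}(X_r-\tilde X_s)\big]dr\,ds .
\]
We have $p_u(o)-p_u(x)\leq Cp_u(o)\min(1,|x|/\sqrt{1+u})$. By \eqref{eq most scales}, replacing the kernel by $p_{r+s}(o)$ therefore costs $o(\log t)$. Fix a small $\delta>0$. For large $t$, Lemma \ref{lem alpha}a), Lemma \ref{lem norm}c) and \eqref{eq a bounds} give $\int_0^r\EE_t[a^+]\geq(\alpha-\delta)(r-\log^2t)_+$ for all $r\leq t$. Since $p_{r+s}(o)$ decreases in each variable,
\[
g(t)\geq\nu(\alpha-\delta)^2\iint_{[\log^2t,\,t]^2}p_{r+s}(o)\,dr\,ds-o(\log t)=\big(\nu(\alpha-\delta)^2-o(1)\big)N(t).
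\]
With Lemma \ref{lem alpha}b), this proves Theorem \ref{thm survival} for $d=4$.

Next let $\delta\in(0,1/2)$, $n:=\lceil t^\delta\rceil$ and $\tau:=t/n$. By Lemma \ref{lem norm}c),e), with high probability $D([(j-1)\tau,j\tau])\leq\sqrt\tau\log t=o(\sqrt t)$ for all $j\leq n$. For $2\leq j<n$, apply Lemma \ref{lem norm}c) on $[\tau,j\tau]$. By the asymptotics just proved, the prefactor is at most $e^{g(t)-g(2\tau)}\leq t^{C\delta}$ for large $t$. Theorem \ref{thm four} with $\theta=\pm c\epsilon t^{-1/2}\log t$ then gives
\[
\PP_t\big(|X^1_{j\tau}-X^1_\tau|>\epsilon\sqrt t\big)\leq4\,t^{C\delta-c\epsilon^2},
\]
with $c,C$ independent of $\delta$. For small $\delta$, a union bound over $j$ and the coordinates concludes the proof.
\end{proof}

For $d=2$ we need a folding inequality. Let $H$ be a vertical or horizontal lattice line, and let $p^H$ be the kernel of a trap killed on $H$. Let $\hat X$ be obtained from $X$ by reflecting one side of $H$ onto the other. Define $\bar a^\pm$ like $a_I^\pm$, but for a trap which fires both at $X_s$ and at its mirror image.

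\begin{lem}\label{lem fold}
Let $O$ be the set of pairs $r<s$ in $I$ for which $X_r$ and $X_s$ lie strictly on opposite sides of $H$. Then
\[
W_X(I)-W_{\hat X}(I)\geq\iint_O\bar a^-(r)\,\bar a^+(s)\,p^H_{s-r}(\hat X_r,\hat X_s)\,dr\,ds\geq0 .
\]
\end{lem}

\begin{proof}
Given the folded trajectory of a trap during $I$, its excursions from $H$ (including the incomplete ones) choose their sides independently and uniformly under $\fm$. For an excursion $i$ let $u_i^\pm:=e^{-\gamma l_i^\pm}$, where $l_i^\pm$ is the time in $i$ during which the folded trap is at $\hat X_s$ and $X_s$ is on the side $\pm$. Let $u_0$ be the corresponding factor for meetings on $H$. The conditional probability of not firing is $u_0\prod_i\frac12(u_i^++u_i^-)$ for $X$, and $u_0\prod_i\frac12(1+u_i^+u_i^-)$ for $\hat X$. The second exceeds the first by at least
\[
\frac12\sum_i(1-u_i^+)(1-u_i^-)\,u_0\prod_{j\neq i}u_j^+u_j^- .
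\]
Let the trap fire at $X_s$ and at its mirror image. The sum is then at least the probability that its first and last firing times lie in one excursion and form a pair in $O$. The $\fm$-measure of this event is twice the stated integral, since the trap may be on either side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm two}]
By recurrence, $E[W([0,t])]=\int_0^tE[a^-(s)]ds=o(t)$, so $Z_t=e^{-o(t)}$ by Jensen's inequality. Events of exponentially small $P$-probability are therefore negligible under $\PP_t$. Fix a small $\delta>0$, and split $[0,t]$ into intervals $J_j$ of a large fixed length $\tau$, with a shorter last one. With high probability $X$ makes at most $2\kappa t$ jumps and $\sum_jW(J_j)\leq\delta^2t$. We work on this event. Call $s$ \emph{regular} if $W([s-\ell,s+\ell]\cap[0,t])\leq\delta\ell$ for all $\ell\geq\tau$. By subadditivity and the Hardy--Littlewood maximal inequality, the other times have measure at most $C\delta t$.

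Let $R:=\lceil\sqrt{10\kappa t}\,\rceil$. Choose an integer $m\in[R,2R]$ and then $y\in\{1,\dots,4m\}$, both uniformly. Let $X'$ be obtained by applying $x\mapsto\mathrm{dist}(x-y,4m\bZ)$ to both coordinates of $X$. Let $X''$ be the fold of $X'$ at $H=\{x_1=m\}$. Up to a lattice isometry, $X'$ arises from $X$ by finitely many folds. So $W_{X'}\leq W_X$ on every interval, by Lemma \ref{lem fold}.

We first bound the gain $\Gamma:=W_{X'}([0,t])-W_{X''}([0,t])$ from above. Let $n_{m,y}$ be the number of jumps of $X$ in which a coordinate leaves $y+m\bZ$. Under $P$, the law of $X''$ has density $2^{n_{m,y}}$ with respect to a simple random walk restricted to staying in a rectangle. Hence $\EE_t[2^{-n_{m,y}}e^{\nu\Gamma}]\leq1$. With high probability, $\nu\Gamma\leq n_{m,y}+2\log t$ for all $(m,y)$. The average of $n_{m,y}$ over $y$ is at most $2\kappa t/m$, so the average of $\Gamma$ is at most $C\sqrt t$.

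For the lower bound we claim that, for the last fold and every regular $s$,
\begin{equation}\label{eq escape}
\bar a^\pm(s)\geq c_\delta\,t^{-C\delta}.
\end{equation}
We treat $\bar a^+$. The law at time $s+\tau$ of a trap started at $(X'_s,s)$, restricted to not having fired, dominates $u_0:=e^{-\gamma\tau}p_\tau(\cdot-X'_s)$. Let $u_j$ be the evolution of $u_0$ up to time $s+2^j\tau$, with mass removed when it fires before time $t$. Suppose that $\norm{u_j}_\infty\leq C_2\norm{u_j}_1/(2^j\tau)$, which holds for $j=0$. The mass lost in the next step is at most $2\norm{u_j}_\infty\delta2^{j+1}\tau\leq4C_2\delta\norm{u_j}_1$. Moreover $\norm{u_{j+1}}_\infty\leq p_{2^j\tau}(o)\norm{u_j}_1$. For a large constant $C_2$ and $\delta\leq1/(8C_2)$, the assumption thus passes to $j+1$. This gives \eqref{eq escape}.

Consider regular times with $s-r\geq\epsilon t$ and $z:=|X^1_s-X^1_r|\geq\epsilon\sqrt t$. We have $\bar z:=\mathrm{dist}(z,4m\bZ)\geq c_\epsilon\sqrt t$ for a fraction at least $c$ of the values of $m$. This is clear for $z\leq R$. For $z>R$, the numbers $z/4m$ cross an interval of length at least $1/8$ in comparable steps of size at most $1/20$, which again suffices. For such $m$, a fraction at least $c_\epsilon$ of the values of $y$ puts the midpoint of $X^1_r$ and $X_s^1$ within $\bar z/4$ of $y+m+4m\bZ$. Then $X'_r$ and $X'_s$ lie on opposite sides of $H$, at distance at least $\bar z/4$ from it, in a square of side $2m$. The local central limit theorem and the reflection principle give $p^H_{s-r}(X''_r,X''_s)\geq c_\epsilon/t$.

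By Lemma \ref{lem fold}, \eqref{eq escape} and the upper bound on $\Gamma$, such pairs have measure $O(t^{3/2+C\delta})=o(t^2)$. The same holds for the second coordinate. As $\epsilon$ and $\delta$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\subsection{Proof of applications}\label{sec proofs appl}

Theorem \ref{thm survival} was proved above for $d=3,4$, and follows from \eqref{eq g crude} for $d\geq5$.

\begin{proof}[Proof of Corollary \ref{cor density}]
We have $\psi_t=e^{g(t)}\cT_t1$. Since $(\cT_t)$ is a self-adjoint contraction semigroup, $\cT_t1$ converges in $L^2(\pi)$. For $d\geq5$, $g(t)$ has a finite limit. For $d=3,4$, $\norm{\psi_t}_2^2=e^{2g(t)-g(2t)}\to\infty$ by Theorem \ref{thm survival}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor drift}]
The density of $\PP^b_t$ with respect to $\PP_t$ is $e^{b\cdot X_t}/\EE_t[e^{b\cdot X_t}]$, and the denominator is at least $1$ by symmetry. Take $\theta$ from Theorem \ref{thm three} and $|b|\leq\theta/2$. Then $\EE^b_t[e^{\theta D_t/2}]\leq\EE_t[e^{\theta D_t}]\leq e^{C\sqrt t}$.
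\end{proof}

\subsection{Proof of Lemmas \ref{lem norm} and \ref{lem alpha}}

\begin{proof}[Proof of Lemma \ref{lem norm}]
a) The operator $A:=\cT[\Phi]\cT[\Phi]^*$ is non-negative definite and preserves positivity. For a bounded unit vector $F$,
\[
\langle F,AF\rangle^m\leq\langle F,A^mF\rangle\leq\norm F_\infty^2\langle1,A^m1\rangle .
\]
Hence $\langle1,A^m1\rangle^{1/m}$ converges to $\norm\Phi^2$, and the formula follows from $g(t)=o(t)$. So $\cT_t$ is a contraction, and $e^{-g(t)}=\norm{\cT_{t/2}1}_2^2$ is non-increasing.

b) By positivity it suffices to consider $\langle F,\cT[\Phi]F'\rangle$ for non-negative unit vectors. This is the integral of $\Phi$ against a measure of mass $\langle F,\cT_\ell F'\rangle\leq1$.

c) We have $\EE_t[\Phi]=e^{g(t)}\langle\cT_r1,\cT[\Phi]\cT_{t-s}1\rangle$.

d) The symmetric part of $\cT[e^Y]$ is $\cT[\cosh Y]$, which gives the equality. The norm of a bounded operator is at most twice its numerical radius. By Berger's power inequality (see \cite{Pea}), the numerical radius of its $n$-th power is at most the $n$-th power of its numerical radius.

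e) By d), $\norm{\cosh\theta X_\ell^1}\leq(1+e^{\lambda\ell/n}E[\cosh\theta X^1_{\ell/n}-1])^n$. Letting $n\to\infty$ gives the first bound. It implies $\norm{\ind_{\{|X_\ell|>x\}}}\leq Ce^{-c\min(x^2/\ell,x)}$, and hence $\norm{|X_\ell|^4}\leq C\ell^2$ for $\ell\geq1$. On intervals of length at most $2$ the diameter has exponential tails, since $\norm\Phi\leq e^{\lambda\ell}E[\Phi]$. Dyadic chaining down to such intervals gives
\[
\norm{D_\ell^4}^{1/4}\leq C\sum_{j\geq0}\big(2^j(2^{-j}\ell)^2\big)^{1/4}\leq C\sqrt\ell .
\]
A union bound over integer times gives the last estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem alpha}]
Fix $\epsilon>0$. There is $\delta>0$ such that $\lambda(\nu'+\delta)-\lambda(\nu')\geq\delta(\alpha-\epsilon)$ for all $\nu'\geq\nu$ close to $\nu$. By Lemma \ref{lem norm}a) and the subadditivity of $W$, the model with density $\nu'$ satisfies
\begin{equation}\label{eq lower tail}
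\big\Vert e^{-\delta W([0,\ell])}\big\Vert\leq e^{-(\lambda(\nu'+\delta)-\lambda(\nu'))\ell}\leq e^{-\delta(\alpha-\epsilon)\ell}.
\end{equation}
For $\nu'=\nu$, Markov's inequality gives a) with $2\epsilon$ in place of $\epsilon$.

For b) we work at a density $\nu'>\nu$ as above, and mark this by a superscript. Write $t=m\tau$ with $m$ an integer and $\tau\in[\tau_0,2\tau_0]$, where $\tau_0$ is large depending on $\epsilon$. Let $T:=n\tau$ and $W_i:=W([(i-1)\tau,i\tau])/\tau$. Since $-\log Z_T$ is concave in the density, $\limsup_T\EE^{\nu'}_T[W([0,T])]/T\leq\alpha$. So \eqref{eq a bounds} gives the first of the bounds
\[
\limsup_n\frac1n\sum_i\EE^{\nu'}_T[W_i]\leq\alpha+\frac{\gamma^2N(\tau)}\tau,\qquad
\limsup_n\frac1n\sum_i\EE^{\nu'}_T[(\alpha-\epsilon-W_i)_+]\leq\frac{\log2}{\delta\tau}.
\]
The second follows from Lemma \ref{lem norm}c) and Jensen's inequality, since $\norm{e^{\delta\tau(\alpha-\epsilon-W_1)_+}}\leq2$ by \eqref{eq lower tail}. For large $\tau_0$ we conclude that
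\begin{equation}\label{eq excess}
\limsup_n\frac1n\sum_i\EE^{\nu'}_T[(W_i-\alpha)_+]\leq2\epsilon .
\end{equation}

Group the $n$ intervals into consecutive blocks $I$ of length $t$, apart from the two end blocks, using one of the $m$ possible offsets. By Jensen's inequality,
\[
\sum_Ig^{\nu'}(|I|)-g^{\nu'}(T)\leq\nu'\,\EE_T^{\nu'}\Big[\sum_IW(I)-W([0,T])\Big].
\]
The expression in brackets is at most the sum, over pairs of small intervals in different blocks, of the $\fm$-measure of firing in both. We bound this by \eqref{eq two firings} and average over the offset, which gives
\[
\Big(\frac nm-2\Big)g^{\nu'}(t)-g^{\nu'}(T)\leq\nu'\sum_{i<j}\min\Big(\frac{j-i}m,1\Big)\tau^2p_{(j-i-1)\tau}(o)\,\EE_T^{\nu'}[W_iW_j].
\]
Now use $W_iW_j\leq\alpha^2+\gamma(W_i-\alpha)_++\gamma(W_j-\alpha)_+$ and \eqref{eq excess}. Letting $n\to\infty$ and then $\nu'\downarrow\nu$, we get
\[
g(t)\leq\nu(\alpha^2+4\gamma\epsilon)\sum_{l\geq1}\tau\min(l\tau,t)\,p_{(l-1)\tau}(o).
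\]
The sum differs from $N(t)$ by at most a constant depending on $\tau_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm GD}}

\begin{proof}
The formula
\[
U_\chi e(f):=e^{-\nu\langle\chi,f\rangle-\nu\langle\chi,\chi\rangle/2}\,e(f+\chi)
\]
preserves inner products, and so defines a unitary (Weyl) operator on $L^2(\pi)$. Therefore
\begin{equation}\label{eq Weyl}
\big\langle1,U_{\chi_n^\circ}\cT[\Phi_n]^*\cdots U_{\chi_1^\circ}\cT[\Phi_1]^*U_{\chi_0^\circ}1\big\rangle\leq\prod_j\norm{\Phi_j}.
\end{equation}
We expand the left side over the path $X$. By Theorem \ref{thm expansion}, for fixed $X$ the vector at time $s$ is a positive multiple of $e(f_s)$, seen from $X_s$. Here $f$ starts from $0$, evolves as in that theorem, and jumps by $\chi_j$ just after time $t_j$. Thus $f=-h+\tilde k$, where $\tilde k$ is defined like $k$ but with killing at rate $\gamma$ on $X$. The left side of \eqref{eq Weyl} is then $e^{\lambda t}E[e^{-\nu W([0,t])+\nu V}\Phi_1\otimes\dots\otimes\Phi_n]$, with
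\[
V=\sum_j\langle\chi_j,h_{t_j}\rangle-\gamma\int_0^t\tilde k_s(X_s)ds-\sum_j\langle\chi_j,\tilde k_{t_j}\rangle-\frac12\sum_j\langle\chi_j,\chi_j\rangle .
\]
The first sum is $\int a^-(s)k_s^*(X_s)ds$, by the definition of $h$. The term $\gamma\int\tilde k_s(X_s)ds$ is the inserted mass which fires, counted at its first firing. Counted at its last firing, it is $\int a^+(s)k_s(X_s)ds$. So the first two terms add up to $S$. By Duhamel's formula,
\[
\sum_j\langle\chi_j,\tilde k_{t_j}\rangle=\sum_j\langle\chi_j,k_{t_j}\rangle-\gamma\int_0^t\tilde k_s(X_s)k^*_s(X_s)ds .
\]
Finally, run a trap backwards from $(y,s)$ until it first fires, at time $\varsigma$ say. Then $k_s(y)-\tilde k_s(y)$ is the expectation of $k_\varsigma(X_\varsigma)$ on the event that it fires. Hence $\Vert\tilde k\Vert_\infty\leq2\norm k_\infty$, and $V\geq S-Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm three}}

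Let $d=3$ and $\delta_0:=\ua/4\gamma$, and write $B(z,R)$ for the Euclidean ball. We first show that leaving a ball in which the walker has spent a long time is costly, whatever weights are present.

\begin{lem}\label{lem move}
For each integer $b\geq2$ and each large enough $K$ there is $c_*=c_*(b,K)>0$ with the following property. Let $\tau\geq1$, $R:=K\sqrt\tau$ and $I_l:=[(l-1)\tau,l\tau]$. For $1\leq i<j\leq b$ and $z\in\bZ^3$, let $\mathcal D$ be the event that $X$ spends time at most $\delta_0\tau$ outside $B(z,R)$ during $I_i$, and time at most $\delta_0\tau$ inside $B(z,2R)$ during $I_j$. If $\Phi_1,\dots,\Phi_b$ are weights of length $\tau$, each prescribing $X_\tau$, then
\[
\norm{\ind_{\mathcal D}\,\Phi_1\otimes\dots\otimes\Phi_b}\leq e^{-c_*\sqrt\tau}\prod_l\norm{\Phi_l}.
\]
\end{lem}

\begin{proof}
Let $\varphi\colon\bZ^3\to[0,1]$ be $1/R$-Lipschitz, equal to $1$ on $B(z,R)$ and equal to $0$ outside $B(z,2R)$. Let $\zeta>0$. For each $l$ with $i\leq l<j$, insert
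\[
-\zeta e^{\tau\Delta}\varphi,\qquad\zeta(1+e^{2\tau\Delta})\varphi,\qquad-\zeta e^{\tau\Delta}\varphi
\]
at the times $(l-1)\tau$, $l\tau$ and $(l+1)\tau$. The fields of this triple vanish outside $I_l\cup I_{l+1}$. With $u=|s-l\tau|$, the pair $(k^*_s,-k_s)$ equals $\zeta(e^{u\Delta}\varphi,e^{(2\tau-u)\Delta}\varphi)$ on $I_l$ and $-\zeta(e^{(2\tau-u)\Delta}\varphi,e^{u\Delta}\varphi)$ on $I_{l+1}$. Since $\norm{e^{u\Delta}\varphi-\varphi}_\infty\leq C/K$ for $u\leq2\tau$, the sum over $l$ telescopes up to this error. On $\mathcal D$, for large $K$,
\[
S\geq\zeta\Big(\int_{I_i}-\int_{I_j}\Big)(a^-+a^+)(s)\,\varphi(X_s)\,ds-\frac{Cb\zeta\tau}K\geq\frac{\zeta\ua\tau}2 .
\]
This used only $\ua\leq a^\pm\leq\gamma$, so it holds whatever the path does outside $[0,b\tau]$. Moreover $Q\leq Cb^2\zeta^2(R^3+\tau)$.

Now repeat the insertion in each of the $2m$ copies in Lemma \ref{lem norm}a), relative to the prescribed positions. In the reversed copies we reverse it and change its sign. The fields of each copy vanish outside that copy, so $S$ and the bound on $Q$ add up over the copies. Taking $\zeta$ to be a small multiple of $b^{-2}K^{-3}\tau^{-1/2}$ gives $\nu(S-Q)\geq2mc_*\sqrt\tau$ on the support of the repeated weight. Apply Theorem \ref{thm GD}, take the $2m$-th root and let $m\to\infty$.
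\end{proof}

\begin{proof}[Proof of Theorem \ref{thm three}]
Fix an integer $b\geq\max(64,4/\delta_0^2)$ and put $B:=16b/\delta_0$. We then choose $K$ large, $\tau_0$ large and $\theta\in(0,1)$ small, in this order. Let $\tau_n:=b^n\tau_0$, $R_n:=K\sqrt{\tau_n}$ and $y_n:=b^{n/2}$. For an interval of length $\tau_n$, let $D$ be the diameter of the path and define
\[
U:=\min_{z\in\bZ^3}\big(\text{time spent outside }B(z,R_n)\big),\qquad\Psi:=By_nU/\tau_n .
\]
We prove by induction that
\begin{equation}\label{eq induction}
\norm{e^\Psi}\leq e^{2y_n}-2,\qquad\norm{e^{\Psi+\theta D}}\leq e^{8y_n}.
\end{equation}
The theorem follows by splitting $[0,\ell]$ into fewer than $b$ intervals of each length $\tau_n\leq\ell$ and a remainder shorter than $\tau_0$.

For $n=0$, Lemma \ref{lem norm}e) gives $\norm{e^\Psi}\leq1+Ce^BK^{-4}\leq2$ for large $K$, uniformly in $\tau_0\geq1$. The second bound then holds for small $\theta$. We also require $5\theta R_0\leq1$.

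Assume \eqref{eq induction} at level $n$. Split an interval of length $\tau_{n+1}$ into its $b$ children, with quantities $D_l,U_l,\Psi_l$ and minimising centres $z_l$. Call a child \emph{good} if $U_l\leq\delta_0\tau_n$. We always have $D\leq\sum_lD_l$ and $\Psi\leq By_{n+1}$. There are three cases.

\emph{Case 1: two good children have centres more than $3R_n$ apart.} The paths with $D>\tau_n^2$ contribute at most $1/2$ to $\norm{e^{\Psi+\theta D}}$, by $\norm\Phi\leq e^{\lambda\ell}E[\Phi]$ and a Poisson tail bound. For the other paths there are at most $\tau_n^{Cb}$ choices of the two children, their centres and the $b$ increments. Lemma \ref{lem move} applies to each choice, with $\Phi_l$ equal to $e^{\theta D_l}$ times the indicator of the increment. For large $\tau_0$ the total contribution is at most
\[
\tfrac12+\tau_n^{Cb}\exp\big(By_{n+1}+8by_n-c_*\sqrt{\tau_0}\,y_n\big)\leq1 .
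\]

Outside Case 1, the balls $B(z_l,R_n)$ of the good children lie in one ball of radius $4R_n\leq R_{n+1}$.

\emph{Case 2: Case 1 fails and some child is not good.} Then $U\leq\sum_lU_l/\delta_0$ and $\sum_l\Psi_l\geq B\delta_0y_n=16by_n$. Hence
\[
\Psi\leq\frac1{\delta_0\sqrt b}\sum_l\Psi_l\leq\frac12\sum_l\Psi_l\leq\sum_l\Psi_l-8by_n .
\]
By \eqref{eq induction}, this case also contributes at most $1$ to $\norm{e^{\Psi+\theta D}}$.

\emph{Case 3: Case 1 fails and all children are good.} Then $\Psi\leq b^{-1/2}\sum_l\Psi_l$, and $D\leq D_i+D_j+5R_n$ for some $i\neq j$.

We add the three contributions and use $\Vert e^{\Psi_l/\sqrt b}\Vert\leq\Vert e^{\Psi_l}\Vert^{1/\sqrt b}$. Since $b\geq64$,
\begin{gather*}
\norm{e^\Psi}\leq2+(e^{2y_n}-2)^{\sqrt b}\leq2+e^{2y_{n+1}}-2^{\sqrt b}\leq e^{2y_{n+1}}-2,\\
\norm{e^{\Psi+\theta D}}\leq2+b^2e^{y_n+16y_n+2y_{n+1}}\leq e^{8y_{n+1}} .
\end{gather*}
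This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm four}}

For $d=4$ no single scale is costly, and we have to add up many scales. We write $X^1_T$ as the sum of two terms. The first is small by Gaussian domination. The second is an average of sums of increments, each of which has been shrunk.

\begin{proof}
Let $\epsilon\in(0,1/100]$, to be fixed at the end, and let $\theta_T:=T^{-1/2-\epsilon}$. Define $\sigma(T)\geq0$ by
\[
w\big(e^{\theta_TX^1_T}\big)=\norm{\cosh\theta_TX^1_T}=1+\tfrac12\sigma(T)^2\theta_T^2T .
\]
By Lemma \ref{lem norm}e), $\sigma$ is bounded on $[1,\infty)$, uniformly in $\epsilon$. As $(\cosh\vartheta x-1)/\vartheta^2$ increases with $|\vartheta|$,
\begin{equation}\label{eq small tilt}
\norm{\cosh\vartheta X^1_T}\leq1+\tfrac12\sigma(T)^2\vartheta^2T\qquad\text{for }|\vartheta|\leq\theta_T .
\end{equation}
We show that $\sigma(T)^2\log T$ is bounded. For large $\ell$, the theorem then follows from \eqref{eq small tilt} and Lemma \ref{lem norm}d) with $T=\ell/\lceil\sqrt\ell\,\rceil$. For bounded $\ell$ it follows from Lemma \ref{lem norm}e).

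Let $T$ be large and $\rho:=T^\epsilon$, so that $\theta_T^2T=\rho^{-2}$. We use the scales
\[
v_0:=T\rho^{-28},\quad L_1:=T\rho^{-17},\quad L_2:=T\rho^{-16},\quad v_1:=T\rho^{-9},\quad u:=T\rho^{-6},
\]
and the interval $I:=[u,T-u]$. Call a term \emph{negligible} if it is bounded by $C\sqrt T\rho^{-2}$. Let $\cG$ be the event that $|X_s-X_r|\leq\rho\sqrt{1+|s-r|}$ for all $r,s\in[0,T]$. By Lemma \ref{lem norm}e) and a union bound over intervals with integer endpoints, $\norm{\ind_{\cG^c}}\leq CT^3e^{-c\rho}$.

\emph{Step 1: the test function.} Let $m_v(x):=\int_{L_1+v}^{L_2+v}p_s(x)\,ds/s$ and $\chi(x):=x_1m_0(x)$. The recurrence relation for Bessel functions gives $p_s(x-e_1)-p_s(x+e_1)=2d\,x_1p_s(x)/s$. Consequently $\chi_v:=e^{v\Delta}\chi$ equals $x_1m_v(x)$, and
\begin{gather*}
\norm{\chi_v}_\infty\leq C\min\big((L_1+v)^{-3/2},L_2v^{-5/2}\big),\qquad\norm{\nabla\chi_v}_\infty\leq C(L_1+v)^{-2},\\
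\int_0^\infty\langle\chi,\chi_v\rangle\,dv\leq C\iint_{[L_1,L_2]^2}\frac{ds\,ds'}{(s+s')^2}\leq C\log\rho,\qquad
M:=\int_{v_0}^{v_1}v\,m_v(o)\,dv\geq c\log\rho .
\end{gather*}
For $J=[r,r+v]$ write $X_J:=X_{r+v}-X_r$. For $v\in[v_0,v_1]$ put
\[
b(J):=\frac{W([r,r+\sqrt T])+W([r+v-\sqrt T,r+v])}{2\gamma\sqrt T}\cdot\frac{m_v(X_J)}{m_v(o)}\in[0,1].
\]
This depends only on the increments in $J$ and is invariant under reversal. By \eqref{eq a bounds} and the local central limit theorem, $b(J)\geq c_K$ if $|X_J|\leq K\sqrt v$, where $c_K\in(0,1)$ does not depend on $\epsilon$. Define
\[
Y:=\frac1M\int_{v_0}^{v_1}m_v(o)\int_{\{r\colon J=[r,r+v]\subset I\}}b(J)X^1_J\,dr\,dv,
\]
so that $Y^*=-Y$. We claim that, for $\vartheta\geq0$,
\begin{equation}\label{eq Y}
\norm{\ind_\cG\,e^{\vartheta Y}}\leq\exp\big(C\vartheta^2T/\log\rho+C\vartheta\sqrt T\rho^{-2}\big).
\end{equation}

To see this, insert $-\beta\chi(\cdot-X_s)ds$ for $s\in I$, as in Remark \ref{rem GD}. As $\chi$ is odd, this contributes to $S$ the amount
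\[
\beta\iint_{r<s}\big(a^-(r)\ind_I(s)+a^+(s)\ind_I(r)\big)\chi_{s-r}(X_s-X_r)\,dr\,ds .
\]
On $\cG$ the double integral equals $2\gamma MY$ up to negligible terms, whatever the path does outside $[0,T]$. Indeed, the lags $s-r<v_0$ contribute at most $CTv_0L_1^{-3/2}$, and the lags $s-r>v_1$ at most $CTL_2v_1^{-3/2}$. The remaining pairs with only one time in $I$ contribute at most $C\sqrt{v_1}$. Next, for a fixed lag, replace $a^-(r)$ by its average over $[r,r+\sqrt T]$, and $a^+(s)$ by its average over $[s-\sqrt T,s]$. This amounts to shifting the other factor in time by at most $\sqrt T$. On $\cG$ the total cost is at most
\[
C\big(\rho\,T^{5/4}/L_1+\sqrt{T/L_1}\big)\leq CT^{1/4}\rho^{18}.
\]
Finally, by \eqref{eq a bounds}, replacing the averages by the values of $W/\sqrt T$ costs at most $C\sqrt{T/L_1}\log T$. All these terms are negligible.

Repeat the insertion, with alternating signs, in the $2m$ copies of Lemma \ref{lem norm}a). In Fourier variables the signs and shifts have modulus one, so the first term of $Q$ is at most $2mT\beta^2\int_0^\infty\langle\chi,\chi_v\rangle dv$. Both fields are bounded by $C\beta$. Hence $Q\leq CmT\beta^2\log\rho$. Theorem \ref{thm GD} with $\beta=\vartheta/(2\gamma\nu M)$ gives \eqref{eq Y}.

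\emph{Step 2: the remainder.} For $v\in[v_0,v_1]$ and $r\in[0,v)$ let
\[
R_{v,r}:=\sum_J(1-b(J))X^1_J,
\]
where the sum is over those intervals $J=u+r+[jv,(j+1)v]$, $j\geq0$, which lie in $I$. On $\cG$ the difference $X^1_T-\sum_JX^1_J$ is at most $C\rho\sqrt u$, which is negligible. Let $\bar R$ be the average of $R_{v,r}$ under the probability measure $M^{-1}m_v(o)\,dr\,dv$. Then
\begin{equation}\label{eq decomposition}
|X^1_T-Y-\bar R|\leq C\sqrt T\rho^{-2}\qquad\text{on }\cG .
\end{equation}

Let $\bar\sigma^2$ be the larger of $1/\log T$ and $\sup\{\sigma(v)^2\colon T\rho^{-31}\leq v\leq v_1\}$. Let $0\leq\vartheta\leq2\theta_T$ and $v\in[v_0,v_1]$. Split $[0,v]$ into equal intervals of length $v'\in[T\rho^{-31},2T\rho^{-31}]$. As $(\bar\sigma\sqrt v)^{-1}\leq\theta_{v'}$, \eqref{eq small tilt} and Lemma \ref{lem norm}d), applied to each coordinate, give $\norm{\exp(|X_v|/(2\bar\sigma\sqrt v))}\leq C$. Since $\vartheta\bar\sigma\sqrt v\leq1/4$ and $\bar\sigma$ is bounded, we can fix $K$, independently of $\epsilon$, such that
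\[
\Xi:=(\cosh\vartheta X^1_v-1)\ind_{\{|X_v|>K\sqrt v\}}\leq\frac{\vartheta^2|X_v|^4e^{\vartheta|X_v|}}{K^2v}
\quad\text{satisfies}\quad\norm\Xi\leq\frac{C\vartheta^2\bar\sigma^4v}{K^2}\leq\frac{\vartheta^2\bar\sigma^2v}4 .
\]
With $b=b([0,v])$ we have, pointwise,
\[
\cosh\big(\vartheta(1-b)X_v^1\big)\leq(1-c_K)\cosh\vartheta X^1_v+c_K(1+\Xi).
\]
Put $q:=c_K/4$. By \eqref{eq small tilt}, the norm of the left side is at most $1+\frac12(1-2q)\bar\sigma^2\vartheta^2v$.

The operator of the weight $e^{\vartheta R_{v,r}}$ is $\cT_{u+r}A^n\cT_{u+r'}$, where $A=\cT[e^{\vartheta(1-b)X^1_v}]$, $n\leq T/v$ and $0\leq r'<v$. By the spectral theorem, $\cT_{u+r}$ and $\cT_{u+r'}$ differ from $\cT_u$ by at most $v_1/u=\rho^{-3}$ in norm. The numerical radius of $\cT_uA^n\cT_u$ is at most that of $A^n$. Lemma \ref{lem norm}d), followed by Jensen's inequality for the average over $(v,r)$, therefore gives
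\begin{equation}\label{eq R}
w\big(e^{\vartheta\bar R}\big)\leq\exp\big(\tfrac12(1-2q)\bar\sigma^2\vartheta^2T+C\rho^{-3}\big).
\end{equation}

\emph{Step 3: the recursion.} Use \eqref{eq decomposition} and H\"older's inequality for $w$, with $\vartheta=\theta_T/q$ in \eqref{eq Y} and $\vartheta=\theta_T/(1-q)$ in \eqref{eq R}. The event $\cG^c$ contributes $O(\rho^{-3})$, by the Cauchy--Schwarz inequality. Since $(1-2q)/(1-q)\leq1-q$,
\[
w\big(e^{\theta_TX^1_T}\big)\leq\exp\Big(\Big[(1-q)\bar\sigma^2+\frac C{\log\rho}\Big]\frac{\theta_T^2T}2+C\rho^{-3}\Big).
\]
The exponent is $O(\rho^{-2})$, so $\sigma(T)^2\leq(1-q)\bar\sigma^2+C/(\epsilon\log T)$ for all large $T$. Put $\Sigma(T):=\sup_{1\leq v\leq T}\sigma(v)^2\log v$, which is finite. We obtain
\[
\Sigma(T)\leq\frac{1-q}{1-31\epsilon}\,\Sigma(T)+C_\epsilon\qquad\text{for all }T\geq1 .
\]
Since $q$ does not depend on $\epsilon$, we may choose $\epsilon<q/31$. Then $\Sigma$ is bounded, as required.
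\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS17} S.~Athreya, A.~Drewitz and R.~Sun. Subdiffusivity of a random walk among a Poisson system of moving traps on $\bZ$. \emph{Math. Phys. Anal. Geom.} 20, 2017.

\bibitem{ADS19} S.~Athreya, A.~Drewitz and R.~Sun. Random walk among mobile/immobile traps: a short review. In \emph{Sojourns in Probability Theory and Statistical Physics III}. Springer, 2019.

\bibitem{ADS} S.~Athreya, A.~Drewitz and R.~Sun. An invariance principle for a random walk among moving traps via thermodynamic formalism. arXiv preprint.

\bibitem{BV} S.~A.~Bethuelsen and F.~V\"ollering. Absolute continuity and weak uniform mixing of random walk in dynamic random environment. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{BP} V.~Betz and S.~Polzer. A functional central limit theorem for polaron path measures. \emph{Comm. Pure Appl. Math.} 75, 2022.

\bibitem{BS} A.~Burchard and M.~Schmuckenschl\"ager. Comparison theorems for exit times. \emph{Geom. Funct. Anal.} 11, 2001.

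\bibitem{Dav} E.~B.~Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109, 1987.

\bibitem{DGRS} A.~Drewitz, J.~G\"artner, A.~F.~Ram\'irez and R.~Sun. Survival probability of a random walk among a Poisson system of moving traps. In \emph{Probability in Complex Physical Systems}. Springer, 2012.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon. Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62, 1978.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem{MV} C.~Mukherjee and S.~R.~S.~Varadhan. Identification of the polaron measure I: fixed coupling regime and the central limit theorem for large times. \emph{Comm. Pure Appl. Math.} 73, 2020.

\bibitem{Nel} E.~Nelson. Interaction of nonrelativistic particles with a quantized scalar field. \emph{J. Math. Phys.} 5, 1964.

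\bibitem{Pea} C.~Pearcy. An elementary proof of the power inequality for the numerical radius. \emph{Michigan Math. J.} 13, 1966.

\bibitem{PS} Y.~Peres and P.~Sousi. An isoperimetric inequality for the Wiener sausage. \emph{Geom. Funct. Anal.} 22, 2012.

\bibitem{Szn} A.-S.~Sznitman. \emph{Brownian Motion, Obstacles and Random Media}. Springer, 1998.

\end{thebibliography}

\end{document}
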